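\documentclass{amsbook}
\usepackage{amsmath,amsthm,amssymb,bm,fullpage,hyperref}
\numberwithin{section}{chapter}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\tm}{\mathsf{t}}
\newcommand{\rem}{\mathsf{r}}
\newcommand{\dm}{\mathsf{d}}
\newcommand{\mm}{\mathsf{m}}

\begin{document}

\title{Strong spatial mixing for colourings of the triangular lattice\\ from the Izergin--Korepin model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We use a face form of the Izergin--Korepin model to determine how many colours are needed for random proper colourings of the triangular lattice to forget an arbitrary boundary condition. The best previous bound was nine.
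\begin{enumerate}
\item We prove that proper $Q$-colourings, $Q\geq3$, have a unique Gibbs measure if and only if $Q\geq5$.
\item For $Q\geq5$ we prove strong spatial mixing on boxes. This property and uniqueness both persist in the antiferromagnetic Potts model at small positive temperature.
\item For $Q\geq5$ we show that a dynamics with blocks of bounded size mixes in $O(n\log n)$ steps on boxes of $n$ sites. Single-site dynamics mixes rapidly on all boxes, for all boundary conditions, if and only if $Q\geq8$.
\end{enumerate}

\setcounter{tocdepth}{1}
\tableofcontents

\chapter{Introduction}

\section{Background}

Proper $Q$-colourings of a lattice are the ground states of the antiferromagnetic Potts model. When $Q$ is large, a uniformly random colouring of a finite region hardly depends on distant boundary colours, and the infinite-volume Gibbs measure is unique. It is a basic problem, in statistical mechanics and in the theory of sampling, to find the least $Q$ for which this happens.

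On the triangular lattice, Salas and Sokal \cite{SS} proved uniqueness for $Q\geq11$ and recorded the expectation that the true condition is $Q\geq5$. Goldberg, Martin and Paterson \cite{GMP} reached $Q\geq10$ and Jalsenius \cite{Jal} reached $Q\geq9$, both by establishing strong spatial mixing. All three proofs are computer assisted. Recent work on general graphs does not improve this bound: the rapid mixing threshold $(1+1/e)\Delta$ of \cite{Yang} exceeds $8$ at degree $\Delta=6$, and the results of \cite{CL} require girth at least five.

The expected value comes from exact solvability. Baxter \cite{Bax86,Bax87} calculated the number of colourings per site by Bethe Ansatz, and found that its analytic form changes at $Q=4$. The underlying integrable system is the nineteen-vertex model of Izergin and Korepin \cite{IK}; see \cite{VJS} for the correspondence. These calculations use periodic boundary conditions, and they do not address the effect of a prescribed boundary.

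\section{Goal of present work}

We settle the remaining cases $5\leq Q\leq8$, by an argument that covers every $Q\geq5$ and needs no computer.

The method uses the Izergin--Korepin model, treated recently by Garbali, Guo and Wheeler \cite{GGW}. They regard a partition function with prescribed boundary states as a function of its spectral parameters. They constrain it by freezing the lattice at special values of those parameters, and they sum products of two such functions by flipping one factor and gluing it to the other. In their setting the outcome is a family of symmetric functions with a Cauchy identity. We apply two similar operations to colourings of a box, and use them to obtain inequalities.

\section{Disambiguation}

Uniqueness of the Gibbs measure is a statement about the worst boundary condition. It does not follow from a formula for the entropy, or from uniqueness among translation-invariant measures. Nor is a gap for the transfer matrix enough as it stands. A boundary row of length $L$ may have overlap $e^{-CL}$ with the leading eigenvector, and a gap compensates for this only at distances larger than $L$. The passage from periodic to arbitrary boundaries occupies Section \ref{sec:double} and Chapter \ref{ch:col}.

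The strong spatial mixing in \cite{GMP,Jal} holds for regions of any shape, whereas ours is for boxes. Some restriction is necessary when $Q=5,6$. The two rows adjacent to a given row can then be coloured so as to leave it the same two colours at every site, and one end of that row determines the other.

\section{Uniqueness and strong spatial mixing}

We identify the triangular lattice with $\mathbb Z^2$, with edges in the directions $(1,0)$, $(0,1)$ and $(1,1)$. Intervals consist of integers, and distances are taken in the maximum norm.

\begin{defn}
A box of width $L\geq8$ and height $H\geq8$ is a translate of $\Lambda=[1,L-1]\times[1,H-1]$. Its frame is $([0,L]\times[0,H])\setminus\Lambda$. A boundary condition $\eta$ is any colouring of the frame, proper or not. For $0\leq\beta<\infty$, the measure $\pi^\eta_{\Lambda,\beta}$ gives each colouring of $\Lambda$ a probability proportional to $e^{-\beta E}$, where $E$ is the number of monochromatic edges meeting $\Lambda$. A filling is a colouring with $E=0$, and $\pi^\eta_\Lambda=\pi^\eta_{\Lambda,\infty}$ is the uniform measure on fillings.
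\end{defn}

Fillings always exist when $Q\geq5$ (Lemma \ref{lem:fill}). A Gibbs measure for proper colourings is a probability measure on proper colourings of the lattice whose conditional law on each finite set, given the colours outside, is uniform on the proper extensions.

\begin{thm}[Theorem \ref{thm:unique} in text]
For $Q\geq3$, proper $Q$-colourings of the triangular lattice have a unique Gibbs measure if and only if $Q\geq5$.
\end{thm}

\begin{thm}[Theorem \ref{thm:ssm} in text]
For each $Q\geq5$ there are $C,c>0$ and $\beta_0<\infty$ with the following property. Let $\beta_0\leq\beta\leq\infty$, let $U$ be a subset of a box $\Lambda$, and let $\eta,\eta'$ be boundary conditions that differ at one site $x$. Then the marginals of $\pi^\eta_{\Lambda,\beta}$ and $\pi^{\eta'}_{\Lambda,\beta}$ on $U$ are within $Ce^{-c\dist(x,U)}$ in total variation.
\end{thm}

It follows that the Potts antiferromagnet with $Q\geq5$ has a unique Gibbs measure, with exponential decay of correlations, at all sufficiently low temperatures.

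\section{Dynamics}

\begin{thm}[Theorem \ref{thm:dyn} in text]
Let $Q\geq5$. A heat-bath dynamics with blocks of bounded size samples $\pi^\eta_\Lambda$ in $O(|\Lambda|\log|\Lambda|)$ steps, uniformly in $\Lambda$ and $\eta$. For $Q\geq8$, single-site Glauber dynamics has relaxation time $O(|\Lambda|)$. For $Q\leq7$ it is reducible for some $\Lambda$ and $\eta$.
\end{thm}

\section{Future directions}

\begin{itemize}
\item {\it Intermediate temperatures.} Uniqueness is expected at every temperature when $Q\geq5$ \cite{SS}. We prove it only near zero temperature, since the integrable structure is absent for finite $\beta$.
\item {\it General regions.} We do not decide strong spatial mixing for arbitrary regions when $Q=7,8$.
\item {\it Rates.} Our constants are not explicit, because Theorem \ref{thm:gap} uses compactness.
\end{itemize}

\section{About the layout of this paper}

Chapter \ref{ch:ik} contains everything that depends on integrability. Chapter \ref{ch:col} derives the mixing properties. The letters $C,c$ denote positive constants that may change from line to line and depend only on $Q$. We write $\|\cdot\|$ for Euclidean and operator norms, and $\|\cdot\|_2$ for the Hilbert--Schmidt norm.

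Several ideas are borrowed. Functional relations for transfer matrices, and the classification of eigenvalues by their zeros, go back to \cite{Str,Res,KZ}; for the Izergin--Korepin fusion relation see also \cite{MP}. Doubling followed by the Cauchy--Schwarz inequality is familiar from reflection positivity \cite{FILS}. The principle that a one-dimensional boundary layer cannot carry influence far is due to Martinelli, Olivieri and Schonmann \cite{MOS}. The last section uses the standard finite-size criterion of \cite{DS,DSVW}.

\chapter{Izergin--Korepin face model}\label{ch:ik}

Section \ref{sec:weights} defines the weights and Section \ref{sec:row} the row operators. In Section \ref{sec:spec} we describe the spectrum of the row operators. In Section \ref{sec:double} we use it to estimate sums of products of two partition functions with prescribed sides.

\section{Definition of the face model and basic relations}\label{sec:weights}

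Define $q\in(-1,0)$ by $Q=2-q-q^{-1}$. Since $Q\geq5$, we have $|q|\leq(3-\sqrt5)/2<0.39$.

\begin{defn}
A square face with corner colours $a,b,c,d$, read anticlockwise from the bottom left, has weight
\[
W_z(a,b,c,d)=\bm1_{a\neq b\neq c\neq d\neq a}\big(\rho_0(z)+\rho_1(z)\delta_{bd}+\rho_2(z)\delta_{ac}\big),
\]
where
\[
\rho_0(z)=\frac{q(1-z)(1-q^3z)}{z},\quad
\rho_1(z)=\frac{(1-q^2z)(1-q^3z)}{z},\quad
\rho_2(z)=\frac{q^2(1-z)(1-qz)}{z}.
\]
We put $u=\rho_1/\rho_0$, $v=\rho_2/\rho_0$ and $z^\vee=q^{-3}/z$.
\end{defn}

The substitution $z\mapsto z^\vee$ fixes $\rho_0$ and exchanges $\rho_1$ with $\rho_2$. This gives a flip symmetry, which we record with the obvious diagonal symmetry:
\begin{equation}\label{flip}
W_z(d,c,b,a)=W_{z^\vee}(a,b,c,d),\qquad W_z(a,d,c,b)=W_z(a,b,c,d).
\end{equation}
When the four sides of the face are properly coloured,
\begin{equation}\label{special}
W_1=\rho_1(1)\delta_{bd},\qquad W_{q^{-2}}=\rho_0(q^{-2})(1-\delta_{ac}),\qquad W_{q^{-1}}=\rho_0(q^{-2})(1-\delta_{bd}).
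\end{equation}
At $z=q^{-2}$, therefore, the model counts proper colourings of the triangular lattice.

Let $\check R_i(z)$ act on colourings $\sigma$ of a path by changing $\sigma_i$ from $b$ to $d$ with weight $W_z(\sigma_{i-1},b,\sigma_{i+1},d)$. Let $J_i$ be the all-ones matrix at site $i$, and let $D_i$ be multiplication by $\delta_{\sigma_i\sigma_{i+1}}$. Put
\[
p_i=(1-D_{i-1})(1-D_i),\quad K_i=J_iD_{i-1}D_iJ_i,\quad
P_i'=\frac{p_i(J_i-K_i)p_i}{Q-2},\quad P_i''=\frac{p_iK_ip_i}{Q-1}.
\]
The operators $P_i'$ and $P_i''$ average $\sigma_i$ over its allowed values, when its two neighbours differ and agree respectively. They are orthogonal projections onto mutually orthogonal subspaces of the range of $p_i$, and
\begin{equation}\label{spectral}
\check R_i(z)=\rho_1(z)\Big[(p_i-P_i'-P_i'')+\frac{z-q^2}{1-q^2z}P_i'+\frac{z-q^3}{1-q^3z}P_i''\Big].
\end{equation}
The three coefficients in the bracket are the eigenvalues of the Izergin--Korepin $R$-matrix of \cite{GGW}, taken in braid form. They have modulus one when $|z|=1$.

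\begin{prop}
The Yang--Baxter equation $\check R_1(x)\check R_2(xy)\check R_1(y)=\check R_2(y)\check R_1(xy)\check R_2(x)$ holds. Moreover, with $g(z)=(1-q^3z)(1-q^2/z)$, for $a\neq d$ we have
\begin{equation}\label{fusion}
\sum_mW_z(a,b,r,m)W_{z/q^2}(m,r,c,d)=\bm1_{r\neq b,c}\;g(z)W_{z/q}(a,b,c,d).
\end{equation}
\end{prop}

\begin{proof}
Each side of the Yang--Baxter equation is a properly coloured hexagon, tiled by three faces around one summed site. A half-turn exchanges the two sides. Put $(z_1,z_2,z_3)=(x,y,(xy)^\vee)$, $u_i=u(z_i)$ and $v_i=v(z_i)$. After division by $\rho_0(z_i)$, face $i$ has weight $1+u_i\delta+v_i\delta'$, where $\delta$ refers to its diagonal through the summed site and $\delta'$ to its other diagonal.

Carry out the sum and expand in Kronecker deltas of the external colours. The only terms not fixed by the half-turn are those equating two, or three, alternate corners. Their coefficients match provided that, for $\{i,j,k\}=\{1,2,3\}$,
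\[
u_ju_k=1+v_i(Q-2+u_j+u_k),\qquad
u_1u_2u_3=-1+e_1+(Q-1)(e_2+e_3)+\sum_{i=1}^3u_iv_jv_k,
\]
where $e_n$ is the $n$-th elementary symmetric polynomial in $v_1,v_2,v_3$. Both identities follow on substituting $u=\frac{1-q^2z}{q(1-z)}$ and $v=\frac{q(1-qz)}{1-q^3z}$.

For \eqref{fusion}, assume $a\neq b\neq r\neq c\neq d$, since otherwise both sides vanish. Write $u,v$ for the values at $z$ and $u',v'$ for those at $z/q^2$. The sum is $\rho_0(z)\rho_0(z/q^2)$ times
\begin{multline*}
(Q-3+u+v')+uv'\delta_{bc}-u\delta_{bd}-v'\delta_{ac}\\
+\big(1+(Q-2)v+vv'\big)\delta_{ar}+\big(1+(Q-2)u'+uu'\big)\delta_{dr}.
\end{multline*}
The last two coefficients are zero, and $Q-3+u+v'=-uv'$. Also $1/v'=u(z/q)$ and $1/u=v(z/q)$. This gives \eqref{fusion}, because $g(z)=-\rho_1(z)\rho_2(z/q^2)/\rho_0(z/q)$.
\end{proof}

We normalize the weights by
\[
\kappa(z)=h(1/z)h(q^3z),\qquad h(t)=\exp\Big(-\sum_{n\geq1}\frac{q^{2n}t^n}{n(1-q^n+q^{2n})}\Big).
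\]
The function $\kappa$ is holomorphic and non-zero for $q^2<|z|<|q|^{-5}$. From $h(t)h(q^2t)=(1-q^2t)h(qt)$ and $h(t)h(q^3t)=(1-q^2t)(1-q^3t)$ we obtain
\begin{equation}\label{kappa}
\kappa(z^\vee)=\kappa(z),\qquad \kappa(z)\kappa(z/q^2)=g(z)\kappa(z/q),\qquad |\kappa(z)|=|\rho_1(z)|\ \text{ for }|z|=1.
\end{equation}
We set $\omega=\kappa(q^{-2})/\rho_0(q^{-2})$. This is Baxter's value \cite{Bax86} for the number of colourings per site.

\section{Row operators}\label{sec:row}

\begin{defn}
For $\bm y=(y_1,\dots,y_N)$ and colourings $\sigma,\sigma'$ of the $N$-cycle, let
\[
T(z)(\sigma',\sigma)=\prod_{i=1}^NW_{z/y_i}(\sigma_i,\sigma_{i+1},\sigma'_{i+1},\sigma'_i),\qquad
\tm(z)=\tm(z;\bm y)=T(z)\Big/\prod_{i=1}^N\kappa(z/y_i).
\]
We call $\bm y$ admissible if $|y_i|=1$ for all $i$, and at least half of the $y_i$ equal $1$.
\end{defn}

\begin{prop}\label{prop:row}
The operators $T(z)$ commute with one another. For admissible $\bm y$ we have $\tm(z)^\dagger=\tm(\bar z^\vee)$. The Laurent polynomial
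\begin{equation}\label{funct}
T(z/q^2)T(z)-\prod_{i=1}^Ng(z/y_i)\cdot T(z/q)
\end{equation}
is divisible by $\prod_i(z-y_i)$.
\end{prop}

\begin{proof}
Commutativity follows in the usual way from the Yang--Baxter equation, since \eqref{spectral} is generically invertible on proper colourings. The adjoint relation follows from \eqref{flip}.

For the last claim, treat the $y_i$ as indeterminates and put $z=y_i$. Label the $i$-th pair of stacked faces as in \eqref{fusion}. By \eqref{special} it freezes: its weight is $\rho_1(1)\rho_0(q^{-2})$ if $m=b$, $a\neq b\neq c\neq d\neq b$ and $r\neq b,c$, and it is zero otherwise. The condition $b\neq c$ is the hypothesis of \eqref{fusion} for the next pair. We may therefore apply \eqref{fusion} to the pairs $i+1,\dots,i+N-1$ in turn, each application providing the hypothesis for the next. The last one imposes $a\neq d$ on pair $i$, whose weight becomes $g(1)W_{1/q}(a,b,c,d)$. Hence \eqref{funct} vanishes at $z=y_i$.
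\end{proof}

We shall vary $Q$ continuously, using the partition algebra $\mathcal P_N(Q)$. The facts we need are the following \cite{HR}.
\begin{itemize}
\item A basis of $\mathcal P_N(Q)$ is given by the set partitions of two rows of $N$ points. The product of two partitions is a power of $Q$ times a partition.
\item For integer $Q$, a partition acts on $(\mathbb C^Q)^{\otimes N}$ by the matrix whose entries indicate that the colours are constant on each block. This action is faithful for $Q\geq2N$.
\item The assignment $e_{2i-1}\mapsto Q^{-1/2}J_i$, $e_{2i}\mapsto Q^{1/2}D_i$ embeds the Temperley--Lieb algebra $TL_{2m}(\sqrt Q)$ in $\mathcal P_m(Q)$. Each diagram maps to $Q^{j/2}$ times a partition, with $|j|\leq m$.
\end{itemize}

Expanding the deltas defines $T(z)\in\mathcal P_N(Q)$ for real $Q\geq5$. Commutativity, the divisibility of \eqref{funct} and the decomposition \eqref{spectral} remain valid. Indeed, they are rational identities in $q$ which hold for all large integers $Q$.

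By an {\it eigenvalue} we mean a function $\phi(z)=\chi(\tm(z))$, where $\chi$ is a character of the unital commutative algebra generated by the Laurent coefficients of $T(z)$. For integer $Q$, the joint eigenvalues of the matrices $\tm(z)$ are of this form.

\section{Spectrum of the row operators}\label{sec:spec}

Put $\A(a,b)=\{z:|q|^{-a}\leq|z|\leq|q|^{-b}\}$, $\A=\A(0,3)$ and $\B=\A(\frac12,\frac52)$. Throughout this section $\bm y$ is admissible. In the three lemmas below, $C$ and $c$ are absolute constants.

\begin{thm}\label{thm:gap}
For each integer $Q\geq5$ there are $\theta<1$, $c>0$ and $N_0$ such that, for $N\geq N_0$ and $z\in\B$,
\[
\tm(z)=\phi_0(z)\Pi+\rem(z),\qquad |\phi_0(z)-1|\leq e^{-cN},\qquad\|\rem(z)\|\leq\theta.
\]
Here $\Pi$ is an orthogonal projection of rank one, independent of $z$, and $\Pi\rem=\rem\Pi=0$.
\end{thm}

The proof is given in Section \ref{ssec:gap}, after three lemmas.

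\subsection{A bound on all eigenvalues}

\begin{lem}\label{lem:apriori}
For real $Q\geq5$, every eigenvalue satisfies $|\phi|\leq Q^6$ on $\A$.
\end{lem}

\begin{proof}
Reflection of partitions is an anti-automorphism. By \eqref{flip} and the maximum principle, it thus suffices to treat $|z|=1$.

Let $\|\cdot\|_1$ denote the sum of the moduli of the coefficients in the basis of partitions. Fix $M$ and put $m=N+M+1$. An $N\times M$ array of normalized faces, with no identifications, is a product $U\in\mathcal P_m(Q)$ of operators $\check R_i/\kappa$. It maps the path along the bottom and right sides to the path along the left and top sides. Identifying the left and right sides, and summing over their intermediate colours, turns $U$ into $\tm(z)^M$. This operation takes each partition to $Q^j$ times a partition, with $0\leq j\leq m$. Write $U=\sum_dc_d\,d$ in Temperley--Lieb diagrams. Then $\|\tm(z)^M\|_1\leq Q^{3m/2}\sum_d|c_d|$.

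Put $\tau=|q|^{1/2}$, so that $\tau+\tau^{-1}=\sqrt Q$, and let $\varsigma=|{+-}\rangle+\tau|{-+}\rangle$. Represent $TL_{2m}$ on $(\mathbb C^2)^{\otimes2m}$ by assigning $\tau^{-1/2}\varsigma$ to each cup and its transpose to each cap. The generators are then self-adjoint, and hence so are the idempotents in \eqref{spectral}. By \eqref{kappa}, $U$ acts as a contraction. Bend the lower ends of all diagrams to the top, and let $\varsigma_d\in(\mathbb C^2)^{\otimes4m}$ carry one copy of $\varsigma$ on each arc of $d$. Every coordinate of $\sum_dc_d\varsigma_d$ then has modulus at most $1$.

To recover the $c_d$ we use the basis of \cite{FK}. In a word in $\pm$, match each $+$ with a later $-$ as one matches brackets. The associated {\it link vector} has $\varsigma$ on each matched pair and the given letter at each other position. The vectors $\varsigma_d$ are link vectors. Appending $+$ to a link vector gives a link vector. Appending $-$ to one with $k$ unmatched letters $+$ gives a combination of link vectors, by applying
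\[
|{+^k-}\rangle=\sum_{j=0}^{k-1}(-\tau)^j\,|{+^{k-1-j}}\rangle\otimes\varsigma\otimes|{+^j}\rangle+(-\tau)^k|{-+^k}\rangle
\]
to those positions. By induction, each standard basis vector is a combination of link vectors whose coefficients have total modulus at most $(1-\tau)^{-4m}$. The $2^{4m}$ link vectors span, so they form a basis. Therefore
\[
\sum_d|c_d|\leq\Big(\frac2{1-\tau}\Big)^{4m}\leq Q^{9m/2}.
\]
We conclude that $\|\tm(z)^M\|_1\leq Q^{6(N+M+1)}$. Take $M$-th roots and let $M\to\infty$.
\end{proof}

\subsection{Isolation of the vacuum}

Call an eigenvalue a {\it vacuum} if $|\phi-1|\leq\frac12$ on $\B$.

\begin{lem}\label{lem:iso}
Let $N$ be large and let $5\leq Q\leq N^3$ be real. For every eigenvalue $\phi$, the function $F(z)=\phi(z)\phi(z/q^2)-\phi(z/q)$ satisfies $|F|\leq e^{-cN}$ on $\A(\frac14,\frac34)$. Every vacuum satisfies $|\phi-1|\leq e^{-cN}$ on $\B$.
\end{lem}

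\begin{proof}
The function $\chi(T(z))/\prod_i\rho_1(z/y_i)$ is holomorphic in the unit disc, and bounded by $Q^6$ on its boundary. Together with Lemma \ref{lem:apriori}, this gives $|F|\leq Q^{12}C^N$ for $|z-1|\leq\frac12$. By Proposition \ref{prop:row} and \eqref{kappa}, $F$ vanishes to order at least $N/2$ at $z=1$. Schwarz's lemma then gives $|F|\leq Q^{12}e^{-N}$ on a fixed arc of the unit circle.

On $\A(0,1)$ we have $|F|\leq2Q^{12}$. The harmonic measure of the arc in this annulus, seen from $\A(\frac14,\frac34)$, is bounded below uniformly in $q$. To see this, average over a circle and apply Harnack's inequality. The two-constants theorem now proves the first claim.

For a vacuum, expand the principal logarithm as $\log\phi=\sum_nG_nz^n$ on $\B$. The function $\sum_nE_nz^n=\log(1+F(z)/\phi(z/q))$ is $O(e^{-cN})$ on $\A(\frac14,\frac34)$, so that $|E_n||q|^{-n/2}\leq Ce^{-cN}|q|^{|n|/4}$. Comparing coefficients on $|z|=|q|^{-1/2}$ gives
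\[
(1-q^{-n}+q^{-2n})G_n=E_n.
\]
For real $x$ we have $1-x+x^2\geq\frac34\max(1,x^2)$. Hence $|G_nz^n|\leq\frac43|E_n||q|^{-n/2}$ on $\B$, and summing over $n$ proves the second claim.
\end{proof}

\begin{lem}\label{lem:count}
Let $N$ be large and let $5\leq Q\leq N^3$ be an integer. The joint eigenvectors of the matrices $\tm(z)$ with vacuum eigenvalues span a space of dimension one.
\end{lem}

\begin{proof}
For real $Q\in[5,N^3]$, let $\Pi(Q)\in\mathcal P_N(Q)$ be the spectral idempotent belonging to the vacua. We claim that it is continuous in $Q$. At a given $Q_0$, choose a linear combination of the Laurent coefficients of $T(z)$ that separates the eigenvalues. For $Q$ near $Q_0$, each eigenvalue is close to one at $Q_0$, and by Lemma \ref{lem:iso} both or neither are vacua. So $\Pi(Q)$ is locally a Riesz projection for a fixed contour.

Now take $Q=N^3$, and let $J$ be the orthogonal projection onto constant functions of $\sigma$. For arguments of equal modulus in $\B$ we have
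\[
\rho_0/\kappa=Q^{-1}\big(1+O(Q^{-1/2})\big),\qquad |u|,|v|\leq CQ^{1/2},\qquad|u||v|\leq C.
\]
The non-negative matrix
\[
Q^{-N}\Big[\prod_i\big(1+|u(z/y_i)|\delta_{\sigma_{i+1}\sigma_i'}\big)\big(1+|v(z/y_{i-1})|\delta_{\sigma_{i-1}\sigma_i'}\big)-1\Big]
\]
thus has row and column sums $O(NQ^{-1/2})$. The matrix $Q^{-N}\bm1_{(\sigma,\sigma')\text{ improper}}$ has Hilbert--Schmidt norm at most $(3N/Q)^{1/2}$. It follows that $\|\tm(z)-J\|=O(N^{-1/2})$ on $\B$. The matrices $\tm(z)$ are normal and commute, so exactly one joint eigenvector has its eigenvalue near $1$, and the others have eigenvalues near $0$. Thus $\Pi=\Pi(N^3)$ acts with rank one, and $\Pi J\Pi$ is a non-zero multiple of $\Pi$.

Let $\mathcal I$ be the ideal spanned by the partitions with no block meeting both rows. It contains $J$. The action is faithful at $Q=N^3$, so $\Pi(N^3)\in\mathcal I$. The rank of $\Pi(Q)$ on $\mathcal P_N(Q)/\mathcal I$ is constant, whence $\Pi(Q)\in\mathcal I$ for all $Q$.

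Finally, let $\mathcal W$ be the module spanned by the set partitions of a single row. A partition in $\mathcal I$ is a pair $(a,b)$ of these. Its trace is $Q^{|a\vee b|}$ both on $\mathcal W$ and, for integer $Q$, on $(\mathbb C^Q)^{\otimes N}$. The required dimension is therefore the rank of $\Pi(Q)$ on $\mathcal W$. This rank is constant in $Q$, and it equals $1$ at $Q=N^3$.
\end{proof}

\subsection{Proof of the spectral decomposition}\label{ssec:gap}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
By normality and Lemmas \ref{lem:iso} and \ref{lem:count}, we need only bound the other joint eigenvalues. If the theorem fails, there is a sequence of them, with $N\to\infty$, whose maximum modulus on $\B$ is at least $1-o(1)$. By Lemma \ref{lem:apriori}, a subsequence converges locally uniformly in the interior of $\A$. Its limit $\phi$ satisfies $\max_\B|\phi|\geq1$ and $\max_\B|\phi-1|\geq\frac12$, as well as
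\[
\phi(z)\phi(z/q^2)=\phi(z/q)\quad(1<|z|<|q|^{-1}),\qquad\overline{\phi(z)}=\phi(\bar z^\vee).
\]
The formula $\phi(z)=\phi(z/q)/\phi(z/q^2)$ continues $\phi$ meromorphically across the unit circle. On that circle the numerator and denominator are complex conjugates, by the second relation. So $\phi$ has modulus one there and has no poles. By symmetry the same holds on the outer circle. The maximum principle forces $\phi$ to be a constant of modulus one, and the first relation gives $\phi=1$. This is a contradiction.
\end{proof}

From now on $Q\geq5$ is a fixed integer. We abbreviate $\tm_N=\tm(q^{-2};1,\dots,1)=\phi_0\Pi+\rem_N$. This matrix is $\omega^{-N}$ times the transfer matrix of proper colourings. By the Perron--Frobenius theorem, $\phi_0>0$ and $\Pi=\psi\psi^T$ for a non-negative unit vector $\psi$.

\section{Doubled partition functions}\label{sec:double}

\begin{defn}
A side condition $\eta$ for $[0,n]\times[0,k]$ is a colouring of columns $0$ and $n$. Let $x$ and $x'$ colour the remaining sites of the bottom and top rows. Define $X_\eta(z)(x',x)$ to be the sum, over the interior colours, of the product of $W_z/\kappa(z)$ over all faces. Write $X_\eta=X_\eta(q^{-2})$.
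\end{defn}

The entries of $\omega^{nk}X_\eta$ count proper colourings. Stacking rectangles multiplies these matrices. Each $X_\eta(z)$ is a submatrix of a product of operators $\check R_i(z)/\kappa(z)$. So \eqref{spectral}, \eqref{flip} and the maximum principle give
\begin{equation}\label{contract}
\|X_\eta(z)\|\leq1\qquad(z\in\A).
\end{equation}

We now sum over $x$ and $x'$ in a way that resembles the Cauchy identity of \cite{GGW}. Flip one rectangle and glue it to another along both its top and bottom rows. The result is a cylinder with $k$ rows of parameter $z$ and $k$ rows of parameter $z^\vee$. By the diagonal symmetry in \eqref{flip}, its column-to-column operator is $\dm(z,z^\vee)$, where
\[
\dm(z,z')=\tm\big(z;1,\dots,1,z/z',\dots,z/z'\big)
\]
has $k$ parameters of each kind. Thus the entries of $\dm(z,z^\vee)^n$ are exactly the sums
\begin{equation}\label{cauchy}
\sum_{x,x'}X_\eta(z)(x',x)\,X_{\eta'}(z)(x',x),
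\end{equation}
with $\eta,\eta'$ agreeing at the four corners. Likewise $\|X_\eta(z)\|_2^2$ is an entry of $\dm(z,\bar z^\vee)^n$.

Put $\dm=\dm(q^{-2},q^{-1})$, a non-negative matrix of size $Q^{2k}$. Closing the cylinder into a torus gives
\begin{equation}\label{torus}
\tr\dm^n=\|\tm_n^k\|_2^2.
\end{equation}
Theorem \ref{thm:gap} does not apply to $\dm$, whose parameters are not admissible. We reach it by interpolating in $z$.

\begin{prop}\label{prop:double}
For large $k$ and $1\leq n\leq e^{ck}$, the following hold.
\begin{enumerate}
\item The entries of $\dm^n$ are at most $2$. In particular $\|X_\eta\|_2^2\leq2$.
\item If $n\geq N_0$, then $\|\rem_n^k\|_2\leq e^{-ck}$.
\item The spectral radius $\lambda$ of $\dm$ satisfies $1\leq\lambda^n\leq2$. There is a non-negative idempotent $P$ of rank one, with $\|P\|\leq e^{Ck}$ and $P\dm=\dm P=\lambda P$, such that $\|\dm^n-\lambda^nP\|\leq e^{Ck-cn}$.
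\end{enumerate}
\end{prop}

\begin{proof}
On the circle $|z|=|q|^{-3/2}$, both $\dm(z,z^\vee)$ and $\dm(z,\bar z^\vee)$ have admissible parameters. Theorem \ref{thm:gap} gives $\|X_\eta(z)\|_2\leq\exp(ne^{-ck})$ there, for every $n$.

We interpolate between this bound and \eqref{contract} on $|z|=|q|^{-3}$, using the three-lines theorem for Schatten norms \cite[Chapter 2]{Simon} in the variable $\log z$. At a fraction $\vartheta$ of the way across, it bounds the norm of index $2/(1-\vartheta)$ by the weighted geometric mean of the two boundary bounds. On $\A(\frac32,\frac52)$ we have $\vartheta\leq\frac23$, so the norm of index $6$ is at most $\exp(ne^{-ck})$. Divide the $k$ rows into three nearly equal groups and apply H\"older's inequality. After decreasing $c$, we get
\begin{equation}\label{HS}
\|X_\eta(z)\|_2\leq\exp(ne^{-ck})\qquad\big(z\in\A(\tfrac32,\tfrac52),\ n\geq1\big).
\end{equation}
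With \eqref{cauchy} this proves (1).

For (2), apply (1) and \eqref{torus} with $k'=\lfloor\varepsilon k\rfloor$ rows. This gives $\|\rem_n^k\|_2\leq2\theta^{k-k'}Q^{k'}$, which suffices for small $\varepsilon$.

For (3), the upper bound on $\lambda$ follows from \eqref{HS}. The lower bound follows from \eqref{torus}, since $\tr\dm^n\geq\phi_0^{2k}\to1$ as $n\to\infty$. Next consider a $2\times2$ minor of $\dm(z,z^\vee)^n$. On $|z|=|q|^{-3/2}$ it is bounded by the product of the two largest singular values, and so by $\theta^n\exp(ne^{-ck})$. On $|z|=|q|^{-5/2}$ it is at most $2\exp(4ne^{-ck})$, by \eqref{HS}. The three-circles theorem shows that all $2\times2$ minors of $\dm^n$ are at most $Ce^{-cn}$ in modulus.

Let $r,l$ be non-negative right and left eigenvectors of $\dm$ for $\lambda$, each with entries summing to $1$. Summing the minors against them gives
\[
\big|\lambda^n\langle l,r\rangle\,\dm^n(a,b)-\lambda^{2n}r(a)l(b)\big|\leq Ce^{-cn}.
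\]
Choose $a,b$ with $r(a),l(b)\geq Q^{-2k}$, and let $n$ be a large constant multiple of $k$. By (1), $\langle l,r\rangle\geq Q^{-4k}/4$. The same inequality now proves (3), with $P=rl^T/\langle l,r\rangle$.
\end{proof}

Since $P\mm P=\tr(P\mm)P$ for every matrix $\mm$, part (3) has the following consequence. If the entries of $\mm$ are at most $8$ in modulus, then
\begin{equation}\label{insert}
\big\|\dm^w\mm\,\dm^w-\tr(\dm^w\mm\,\dm^w)\,P\big\|\leq e^{Ck-cw}\qquad(1\leq w\leq e^{ck}).
\end{equation}

\chapter{Colourings with arbitrary boundary conditions}\label{ch:col}

Section \ref{sec:fill} collects the combinatorial estimates. In Section \ref{sec:factor} we show that the partition function of a thin strip nearly factorizes. This yields weak mixing in very flat boxes in Section \ref{sec:weak}, which is improved to a local coupling in Section \ref{sec:strong}. The main theorems are proved in Section \ref{sec:main}.

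\section{Fillings}\label{sec:fill}

\begin{lem}\label{lem:fill}
For $Q\geq5$, every boundary condition on every box has a filling.
\end{lem}

\begin{proof}
Colour the lowest row of the box from right to left. Each site has at most four coloured neighbours when its turn comes, so this can be done. Columns are treated symmetrically. We may thus assume $L=H=8$.

Take the centre of the box as origin. The box consists of the hexagon $|i|,|j|,|i-j|\leq3$ and two triangular corners. Colour the corner $i-j\geq4$ row by row as above, and the other corner symmetrically. Call a site {\it marked} if $3$ divides $i+j$. Marked sites are pairwise non-adjacent.

The outer ring of the hexagon is a cycle of length $18$. Its six corners are marked and have three coloured neighbours. Its other sites are unmarked and have two, and we forbid them the colour $Q$. Every site of the ring has at least two available colours, and an even cycle can be coloured from any such lists.

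Give the colour $Q$ to all the marked sites inside the ring. What remains is the six corners of the next ring, and the six neighbours of the origin. Colour them in this order. Each sees at most four colours.
\end{proof}

\begin{lem}\label{lem:lower}
Let $n\geq N_0+5$. For every proper side condition on $[0,n]\times[0,k]$ we have $\|X_\eta\|\geq e^{-Ck}$. If $k\geq16$, the entry of $X_\eta$ given by any proper boundary condition is at least $e^{-C(n+k)}$.
\end{lem}

\begin{proof}
Cut open a proper colouring of the cylinder of circumference $n-5$, and place it in columns $3,\dots,n-3$. The two remaining columns on each side can be coloured in zigzag order. Each of their sites has at most two earlier neighbours, and at most two neighbours outside these columns. Let $\xi(x)=\psi(x_3,\dots,x_{n-3})$, so that $\|\xi\|^2\leq Q^4$. The injection just described gives
\[
\omega^{nk}\langle\xi,X_\eta\xi\rangle\geq\omega^{(n-5)k}\phi_0^k,
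\]
which proves the first claim.

Apply it to rows $7,\dots,k-7$. These have at least $\omega^{n(k-14)}e^{-Ck}$ proper colourings with the given sides. Erase the interior sites of rows $7$ and $k-7$, which loses at most a factor $Q^{2n}$. Then fill the top and bottom boxes of height $8$ by Lemma \ref{lem:fill}.
\end{proof}

\section{Approximate factorization}\label{sec:factor}

\begin{prop}\label{prop:factor}
Let $s$ be large and even, and let $3s^2\leq L\leq e^{cs}$. Let $S=X_\eta$, for a proper side condition on $[0,L]\times[0,s]$. For every $D\geq0$ there is a decomposition $S=S^g+S^b$ into non-negative matrices, and there are non-negative vectors $u,v$, such that
\[
\|S^b\|\leq\tfrac14e^{-D},\qquad uv^T\leq S^g\leq e^{\Delta}uv^T\ \text{ entrywise},\qquad\Delta=Cs^2(D+s).
\]
In particular $\|u\|\|v\|\leq\|S^g\|\leq\|S\|\leq1$.
\end{prop}

\begin{proof}
{\it Good and bad intervals.} Call a row $\hat x$ on the $N$-cycle {\it regular} if $\psi(\hat x)>0$ and $\|\rem_N^{s/2}\delta_{\hat x}\|\leq\frac12\psi(\hat x)$. Let $s^2\leq N\leq L$. Since $\rem_N$ is normal, any two regular rows satisfy
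\begin{equation}\label{regular}
\tfrac12\psi(\hat x')\psi(\hat x)\leq\tm_N^s(\hat x',\hat x)\leq2\psi(\hat x')\psi(\hat x).
\end{equation}
Also, by Proposition \ref{prop:double}(2),
\begin{equation}\label{irregular}
\sum_{\hat x\text{ not regular}}\|\tm_N^s\delta_{\hat x}\|^2\leq8\|\rem_N^{s/2}\|_2^2+\|\rem_N^s\|_2^2\leq e^{-cs}.
\end{equation}

In this proof an interval means a set $I=[i_1,i_2]\subset[s^2,L-s^2]$ with at least three elements. Associate with $I$ the cycle obtained from $[i_1-s^2,i_2+s^2]$ by identifying its ends. A row $x$ is {\it good} on $I$ if $x|_I$ extends to a regular row on this cycle, and {\it bad} otherwise. Let $m(x)$ be the largest number of intervals, at mutual distance at least $2s^2$, on each of which $x$ is bad.

Fix an integer $m\geq0$. Let $S^g$ consist of the entries $S(x',x)$ with $m(x),m(x')\leq m$, and put $S^b=S-S^g$.

{\it The bad part.} Consider $m+1$ separated intervals $I_j$. The sum of $S(x',x)^2$ over all $x'$, and over the $x$ that are bad on every $I_j$, is an entry of a product
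\[
\dm^{n_0}B_1\dm^{n_1}\cdots B_{m+1}\dm^{n_{m+1}},\qquad B_j=\dm^{s^2}\mm_j\dm^{s^2}.
\]
Here $\dm$ is the operator for $s$ doubled rows. The matrix $\mm_j$ is the power of $\dm$ spanning $I_j$, with the indicator of badness inserted. The trace of $B_j$ is a sum over the cycle associated with $I_j$, and it is at most $e^{-cs}$ by \eqref{irregular}. By \eqref{insert}, $B_j=\varepsilon_jP+E_j$ with $0\leq\varepsilon_j\leq e^{-cs}$ and $\|E_j\|\leq e^{-cs^2}$.

Expand the product. Each run of consecutive factors $P$, with the adjacent powers of $\dm$, collapses to at most $2P$. Each factor $E_j$ creates at most one further run, at a cost $e^{Cs}$. The entry is therefore at most $e^{Cs}(2e^{-cs})^{m+1}$.

There are at most $L^{2(m+1)}$ choices of intervals, and the top row is treated in the same way. If the constant in the hypothesis $L\leq e^{cs}$ is small enough, we obtain $\|S^b\|\leq e^{Cs-csm}$. This is at most $\frac14e^{-D}$ for some $m\leq C(1+D/s)$.

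{\it The good part.} Call a bottom or top row {\it compatible} if, together with $\eta$, it is properly coloured. By Lemma \ref{lem:fill}, $S(x',x)>0$ exactly when both rows are compatible. Let $Y_I(x',x)$ count the proper colourings of $I\times[0,s]$ with bottom and top rows $x|_I$ and $x'|_I$.

Suppose that $p$ separated intervals leave $n$ columns uncovered. For compatible rows,
\begin{equation}\label{cut}
Q^{-2sp}\prod_IY_I(x',x)\leq\omega^{Ls}S(x',x)\leq Q^{sn}\prod_IY_I(x',x).
\end{equation}
The upper bound holds by restriction. For the lower bound, erase the interior sites of the first and last column of each $I\times[0,s]$, and fill the gaps by Lemma \ref{lem:fill}.

The same comparison holds on the cycle associated with $I$. Together with \eqref{regular}, it shows that
\[
\frac{Y_I(x_1',x_1)Y_I(x_2',x_2)}{Y_I(x_1',x_2)Y_I(x_2',x_1)}\leq e^{Cs^3}
\]
whenever all four rows are good on $I$.

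Now take four compatible rows, each with $m(\cdot)\leq m$. Starting from $i_1=s^2$, find the least $i_2$ such that one of them is bad on $[i_1,i_2]$. Keep $[i_1,i_2-1]$ if it has at least three elements, and start again from $i_2+2s^2$. If there is no such $i_2$, keep $[i_1,L-s^2]$ on the same condition, and stop. There are at most $4m$ restarts. So at most $4m+1$ intervals are kept, they leave $O(s^2(m+1))$ columns uncovered, and all four rows are good on each.

By \eqref{cut}, the cross-ratio of $S$ on these rows is at most $e^{Cs^3(m+1)}$. Fixing $x_2$ and $x_2'$ gives the vectors $u$ and $v$, which we set to zero on all rows that are incompatible or have $m(\cdot)>m$.
\end{proof}

\section{Weak mixing in flat boxes}\label{sec:weak}

\begin{thm}\label{thm:weak}
Let $k$ be large and $3k^2\leq L\leq\exp(k^{1/6})$. In the box of width $L$ and height $4k$, put $U=[k^2,L-k^2]\times\{2k\}$. For any two proper boundary conditions, the laws of the colouring of $U$ are within $e^{-ck}$ in total variation.
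\end{thm}

\begin{proof}
Let $f_0$ be a function of the colours on $U$, with $|f_0|\leq1$. Put $f=f_0-\langle\psi,f_0\psi\rangle$, where $\psi$ is the leading eigenvector on the $L$-cycle. It suffices to show that $|\pi^\eta_\Lambda(f)|\leq e^{-ck}$ for every proper $\eta$.

Let $s$ be the largest even integer not exceeding $k^{1/5}$. For $0\leq j\leq s^4$, cut the box along rows $js$ and $4k-js$. Let $X_j$ be the matrix of the middle part, and let $X_j[f]$ be the same matrix with $f$ inserted. Let $\alpha_j$ and $\alpha_j'$ be the vectors given by the bottom and top parts. The normalized number of fillings is
\[
Z=\langle\alpha_j',X_j\alpha_j\rangle.
\]
Define $\Theta_j=\log\big(\|\alpha_j\|\|\alpha_j'\|\|X_j\|_2/Z\big)\geq0$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
|\pi^\eta_\Lambda(f)|\leq e^{\Theta_j}\,\frac{\|X_j[f]\|_2}{\|X_j\|_2}.
\end{equation}

{\it Step 1: the ratio in \eqref{CS} is at most $e^{-ck}$.} Let $\dm$ be the operator for the doubled middle part, and put $w=k^2$. Then $\|X_j[f]\|_2^2$ is an entry of $\dm^w\mm\,\dm^w$, where $\mm$ is $\dm^{L-2w}$ with $f$ inserted in both copies. The number $\|X_j\|_2^2$ is the same entry of $\dm^L$.

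Put $k'=2k-js\geq k$. As in \eqref{torus},
\[
\tr(\dm^w\mm\,\dm^w)=\|\tm_L^{k'}f\,\tm_L^{k'}\|_2^2\leq e^{-ck},\qquad\tr\dm^L\geq\tfrac12.
\]
The first inequality uses $\Pi f\Pi=0$ and Proposition \ref{prop:double}(2). Applying \eqref{insert} to both matrices and eliminating the entry of $P$, we find
\[
\|X_j[f]\|_2^2\leq2e^{-ck}\|X_j\|_2^2+e^{-ck^2}.
\]
This suffices, since $\|X_j\|_2\geq e^{-Ck}$ by Lemma \ref{lem:lower}.

{\it Step 2: slow variation makes $\Theta$ small.} We have
\[
\alpha_{j+1}=S\alpha_j,\qquad\alpha'_{j+1}=S'^T\alpha'_j,\qquad X_j=S'X_{j+1}S,
\]
where $S$ and $S'$ are matrices of $s$ rows. By \eqref{contract}, the norms $\|\alpha_j\|$ and $\|\alpha_j'\|$ are non-increasing in $j$, and $\|X_j\|_2$ is non-decreasing.

Suppose that each of the three changes by a factor at most $e^D$ between $j$ and $j+1$. Apply Proposition \ref{prop:factor} to $S$ and $S'$, with vectors $u,v$ and $u',v'$. The bad parts contribute at most half of each of $\|\alpha_{j+1}\|$, $\|\alpha'_{j+1}\|$ and $\|X_j\|_2$. Hence
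\begin{gather*}
\|\alpha_{j+1}\|\leq2e^\Delta\|u\|\langle v,\alpha_j\rangle,\qquad
\|\alpha'_{j+1}\|\leq2e^\Delta\|v'\|\langle u',\alpha'_j\rangle,\\
\|X_j\|_2\leq2e^{2\Delta}\|u'\|\|v\|\langle v',X_{j+1}u\rangle.
\end{gather*}
In the other direction, $Z\geq\langle u',\alpha_j'\rangle\langle v',X_{j+1}u\rangle\langle v,\alpha_j\rangle$. Multiplying the three bounds, we obtain
\begin{equation}\label{slow}
\Theta_{j+1}\leq\log8+D+4\Delta\leq Cs^2(D+s).
\end{equation}

{\it Step 3: iteration.} Since $e^{-Ck}\leq\|X_j\|_2\leq2$, the total increase of $\log\|X_j\|_2$ is at most $Ck$. Since $\Theta_j\geq0$, the total decrease of $\log(\|\alpha_j\|\|\alpha_j'\|)$ after an index $i$ is at most $\Theta_i+Ck$. Among the $s^3$ steps following $i$, there is thus one with $D\leq(\Theta_i+Ck)/s^3$. By \eqref{slow}, some $i'\in(i,i+s^3]$ satisfies
\[
\Theta_{i'}\leq\frac{C(\Theta_i+k)}{s}+Cs^3\leq\tfrac13\Theta_i+Ck^{4/5}.
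\]
Lemma \ref{lem:lower} gives $\Theta_0\leq CL\leq3^s$. After $s$ rounds we reach an index $j\leq s^4$ with $\Theta_j\leq Ck^{4/5}$. Substituting this and Step 1 into \eqref{CS} completes the proof.
\end{proof}

\section{Localization of disagreements}\label{sec:strong}

In this section boundary conditions need not be proper. The {\it overlap} of two laws is one minus their total variation distance. For even $H\geq16$, let $p(n,H)$ be the least overlap between the laws of the middle row, over all pairs of boundary conditions on the box of width $n$ and height $H$. Conditioning on the frame of a shorter box shows that $p(n,H)$ is non-decreasing in $H$.

\begin{lem}\label{lem:overlap}
If $\ell$ is large, $8\leq n\leq\ell$ and $H\geq5\log^6\ell$, then $p(n,H)\geq\ell^{-1/10}$.
\end{lem}

\begin{proof}
First let $H=16$. Each end site of the middle row has two neighbours in the frame, and so it sees at most four colours in the two boundary conditions together. Hence some proper colouring of the middle row is allowed by both. By Lemma \ref{lem:fill} it extends to a filling of each. This gives $p(n,16)\geq Q^{-15n}$.

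Next let $n$ be large, $k=\lceil\log^6n\rceil$ and $H\geq4k+2$. Apply Theorem \ref{thm:weak} to the box of height $4k$ with the same middle row whose frame uses columns $1$ and $n-1$. That frame is properly coloured under both measures. We can therefore couple them so that, with probability at least $\frac12$, they agree on the middle row except for its first and last $k^2$ sites. Now resample the two end boxes, of width $k^2+1$, coupling their middle rows optimally. These boxes are conditionally independent, so
\[
p(n,H)\geq\tfrac12\,p(k^2+1,H)^2.
\]
Use this inequality twice, stopping earlier if the width is bounded. The resulting width is $O((\log\log\ell)^{12})$, and the first bound gives $p(n,H)\geq\exp(-C(\log\log\ell)^{12})$.
\end{proof}

\begin{prop}\label{prop:local}
Let $\ell$ be large, and let $\Lambda$ be a box of width and height at most $\ell$. Suppose that $\eta,\eta'$ differ at a single site $x$. Then $\pi^\eta_\Lambda$ and $\pi^{\eta'}_\Lambda$ have a coupling in which the expected number of disagreeing sites is at most $5\ell^{1/2}$.
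\end{prop}

\begin{proof}
Put $r=\lfloor\ell^{1/4}\rfloor$, and suppose that the box contains the row lying $r$ above $x$. Let $H$ be the least even integer that is at least $5\log^6\ell$. Reveal the rows at heights $H,2H,\dots$ above $x$, in turn and in both copies.

Given the earlier rows, the law of the next one is a mixture of laws of the middle row of a box of height $H$. By Lemma \ref{lem:overlap}, the two copies can be made to agree on it with probability at least $\ell^{-1/10}$. Once they agree, all higher rows have the same conditional law. There are at least $\ell^{1/5}$ attempts below height $r$. So the laws of the colouring at height $r$ and above are within $\ell^{-10}$ in total variation.

Couple these marginals optimally. On the event that they agree, we are left with a smaller box and two boundary conditions that again differ only at $x$. Repeat the argument downwards, to the left and to the right, using the symmetries of the lattice, and omitting any direction in which the box is too short. With probability at least $1-4\ell^{-10}$, all disagreements lie within distance $r$ of $x$. Their expected number is at most $(2r+1)^2+4\ell^{-8}$.
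\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

\subsection{Block dynamics}

Divide the columns of a box $\Lambda$ into consecutive groups of between $7$ and $13$, and divide its rows likewise. This partitions $\Lambda$ into cells. For a large constant $b$, a {\it block} is a non-empty intersection of $\Lambda$ with a $b\times b$ square of cells. The square may extend beyond $\Lambda$, and blocks are counted with multiplicity. Every block is a box of width and height at most $\ell=13b+1$. Each site of $\Lambda$ lies in $b^2$ blocks, and in the frames of at most $4b+4$. The number $n_B$ of blocks is at most $b^2|\Lambda|$.

One step of the {\it block dynamics} chooses a uniformly random block and resamples it, using the current colours on its frame as boundary condition. By Lemma \ref{lem:fill}, this is defined on all colourings, even when $\beta=\infty$. The measure $\pi^\eta_{\Lambda,\beta}$ is reversible for it.

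Let $\mathsf w$ be a positive function that varies by a factor at most $2$ on each block together with its frame. Let $\mathcal D$ be the transportation distance for the metric $\sum_x\mathsf w(x)\bm1_{\sigma_x\neq\sigma'_x}$.

\begin{lem}\label{lem:contract}
There are $b$ and $\beta_0$ such that, for $\beta_0\leq\beta\leq\infty$, one step of the block dynamics contracts $\mathcal D$ by the factor $1-b^2/(2n_B)$.
\end{lem}

\begin{proof}
Fix $b$ so large that Proposition \ref{prop:local} applies and $12\ell^{1/2}(4b+4)\leq b^2/2$. There are finitely many shapes of block and boundary conditions on them. By Lemma \ref{lem:fill}, in each case the measure at inverse temperature $\beta$ converges to the uniform measure on fillings as $\beta\to\infty$. So the proposition holds for all $\beta\geq\beta_0$, with $6\ell^{1/2}$ in place of $5\ell^{1/2}$.

Consider two colourings that differ only at $x$. A block containing $x$ removes the disagreement. A block with $x$ in its frame adds at most $12\ell^{1/2}\mathsf w(x)$ in expectation. All other blocks are updated identically. This proves the contraction for such pairs. The triangle inequality extends it to all pairs, as in path coupling \cite{BD}.
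\end{proof}

\subsection{Strong spatial mixing and uniqueness}

\begin{thm}\label{thm:ssm}
Let $Q\geq5$ and $\beta_0\leq\beta\leq\infty$. If $\eta,\eta'$ differ at one site $x$ of the frame of a box $\Lambda$, then the marginals of $\pi^\eta_{\Lambda,\beta}$ and $\pi^{\eta'}_{\Lambda,\beta}$ on any $U\subset\Lambda$ are within $Ce^{-c\dist(x,U)}$ in total variation.
\end{thm}

\begin{proof}
Take $\mathsf w(y)=2^{-\dist(y,U)/\ell}$, and write $\pi,\pi'$ for the two measures. Their dynamics differ only on the boundedly many blocks with $x$ in the frame. Stationarity and Lemma \ref{lem:contract} give
\[
\mathcal D(\pi,\pi')\leq\Big(1-\frac{b^2}{2n_B}\Big)\mathcal D(\pi,\pi')+\frac{C\,\mathsf w(x)}{n_B}.
\]
Thus $\mathcal D(\pi,\pi')\leq C\mathsf w(x)$. Since $\mathsf w=1$ on $U$, this bounds the total variation distance on $U$.
\end{proof}

\begin{thm}\label{thm:unique}
For $Q\geq3$, proper $Q$-colourings of the triangular lattice have a unique Gibbs measure if and only if $Q\geq5$. For $Q\geq5$ and $\beta_0\leq\beta\leq\infty$, the Gibbs measure is unique and has exponential decay of correlations.
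\end{thm}

\begin{proof}
Let $Q\geq5$. Change one boundary condition into another one site at a time. By Theorem \ref{thm:ssm}, the marginals on $U$ differ by at most $C\sum_xe^{-c\dist(x,U)}$, where the sum is over the frame. For fixed $U$ this tends to zero exponentially as a centred square box grows. The restriction of any Gibbs measure to a box is a mixture of the measures $\pi^\eta_{\Lambda,\beta}$, so uniqueness and the decay of correlations follow.

For $Q=3$ take $\sigma(i,j)=i+j\bmod3$, and for $Q=4$ take $\sigma(i,j)=i+2j\bmod4$. In both cases the sites $(i+1,j)$, $(i,j+1)$ and $(i+1,j+1)$ carry every colour other than $\sigma(i,j)$. No finite modification of $\sigma$ is proper, as one sees at a modified site with $i+j$ maximal. So the point mass at $\sigma$ is a Gibbs measure, and permuting the colours gives others.
\end{proof}

\subsection{Mixing times}

\begin{thm}\label{thm:dyn}
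Let $Q\geq5$. For $\beta_0\leq\beta\leq\infty$, the block dynamics is within $\varepsilon$ of $\pi^\eta_{\Lambda,\beta}$ in total variation after $C|\Lambda|\log(|\Lambda|/\varepsilon)$ steps. At $\beta=\infty$, single-site Glauber dynamics has relaxation time at most $C|\Lambda|$ if $Q\geq8$, and it is reducible for some $\Lambda,\eta$ if $Q\leq7$.
\end{thm}

\begin{proof}
The first claim is Lemma \ref{lem:contract} with $\mathsf w=1$.

A chain that contracts a transportation distance by a factor $1-\gamma$ has spectral gap at least $\gamma$ \cite[Theorem 13.1]{LP}. Hence, under $\pi^\eta_\Lambda$,
\[
\Var f\leq2b^{-2}\sum_B\mathbb E\Var_Bf,
\]
where $\Var_B$ denotes the variance conditional on the colours outside $B$.

Let $Q\geq8$. Any two fillings of a block are then connected by single-site moves \cite{Jer}. Indeed, before giving a site its target colour, we can move each neighbour holding that colour to a different one, since every site has at least two allowed colours. Sites that already have their target colours are not disturbed. There are finitely many blocks and boundary conditions, so $\mathbb E\Var_Bf\leq C\sum_{x\in B}\mathbb E\Var_xf$. Summing over blocks gives $\Var f\leq C\sum_x\mathbb E\Var_xf$, which is the bound on the relaxation time.

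For $Q=5,6,7$, every site of the colouring $i+2j\bmod Q$ sees all the other colours. Use this colouring as boundary condition on a large box. It is then a filling that admits no single-site move. It is not the only filling, since Lemma \ref{lem:fill} allows a middle row to be prescribed differently.
\end{proof}

\begin{rmk}
Since there are at most $Q^{|\Lambda|}$ fillings, the bound on the relaxation time gives a single-site mixing time $O(|\Lambda|^2)$ for $Q\geq8$. For boxes, this extends the bound of \cite{Jal} from nine colours to the least possible number.
\end{rmk}

\end{document}
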